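\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\kF}{k_{\mathrm F}}
\newcommand{\BF}{B_{\mathrm F}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Hz}{\mathbb H_0}
\newcommand{\Y}{\mathbb Y}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\sh}{\mathfrak s}
\newcommand{\Oc}{\mathcal O}
\newcommand{\di}{\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Correlation Energy of a Mean--Field Fermi Gas to All Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the ground state energy of a three--dimensional Fermi gas in the mean--field regime up to an error smaller than any inverse power of the particle number. The first correction to Hartree--Fock theory is the random--phase approximation. The following ones are explicit finite sums of diagrams built from the dynamically screened interaction. The potential is a trigonometric polynomial which need be neither small nor repulsive. In particular, we prove the conjecture of Benedikter, Nam, Porta, Schlein and Seiringer on attractive interactions whenever the homogeneous gas is stable in Thomas--Fermi theory. Under their local condition alone, the expansion describes a long--lived state which need not be the ground state.
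\end{abstract}

\tableofcontents

\section{Introduction and Main Result}

Bose gases in the mean--field regime are understood far beyond mean--field theory. Bogoliubov's approximation was justified in \cite{Sei11}, and the low--lying eigenvalues were later expanded to every order in $1/N$ \cite{BPS21}. Fermi gases are harder, because a Fermi surface carries a diverging number of excitations of low energy. The accuracy of Hartree--Fock theory was established in \cite{Bac92,GS94}. What remains, the correlation energy, had been predicted in the 1950s by the \emph{random--phase approximation} (RPA) \cite{Mac50,BP53,GB57}.

After the second--order result \cite{HPR20}, Benedikter, Nam, Porta, Schlein and Seiringer proved this prediction by bosonizing particle--hole pairs \cite{BNPSS20,BNPSS21}. They considered small potentials with non--negative, compactly supported Fourier transform. Large potentials were treated in \cite{BPSS23,CHN23a}, the Coulomb potential in \cite{CHN23b,CHN24}, and two dimensions in \cite{CL26}. An upper bound in the thermodynamic limit was recently obtained in \cite{BLPS26}.

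These works leave two questions, both raised in \cite{BNPSS21}. The first is what comes after the RPA. Physicists regard it as the first term of a series in the screened interaction \cite{CM64,Hed65}, but the corrections to the picture of free bosons are notoriously hard to compute with operator methods \cite{Kop97}. In the proofs just mentioned they are error terms. With $\hbar=N^{-1/3}$, the RPA energy has order $\hbar$, while the remainder is $\Oc(\hbar^{17/16})$ in \cite{BNPSS21} and $\Oc(\hbar^{7/6-\varepsilon})$ in \cite{CHN24}. The second question concerns the sign of the potential. The known lower bounds use $\hat V\ge0$ in an essential way. It was conjectured in \cite{BNPSS21} that the RPA formula also holds for attractive potentials, provided that the logarithm in it makes sense. We address both questions for the Hamiltonian of \cite{BNPSS21}.

Our method is a rigorous form of bosonization by functional integration, for which see \cite{FGM95,Kop97}. Auxiliary fields and regularized determinants are classical tools of constructive field theory, for instance in the $1/N$ analysis of the Gross--Neveu model \cite{KMR95}. Convergent expansions for weakly coupled Fermi liquids in infinite volume, such as \cite{DMR01,FKT04}, rest on multiscale cluster expansions. We need no such expansion, and the coupling does not have to be small.

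\subsection{Many--Body Hamiltonian in the Mean--Field Regime}

On the antisymmetric functions in $L^2(\mathbb T^{3N})$, with $\mathbb T^3=\mathbb R^3/2\pi\Z^3$, let
\[
H_N=\hbar^2\sum_{i=1}^N(-\Delta_{x_i})+\frac1N\sum_{i<j}V(x_i-x_j),\qquad V(x)=\sum_{k\in\Z^3}\hat V(k)e^{ik\cdot x},\qquad \hbar=N^{-1/3}.
\]
Throughout, $\hat V$ is real, even and finitely supported, and $\Sc=\operatorname{supp}\hat V\setminus\{0\}$. We take $N=|\BF|$, where $\BF=\{p\in\Z^3:|p|\le\kF\}$ and $\kF\to\infty$. Without changing $\BF$ we may assume $\kF^2\in\Z+\frac12$. Then
\[
e_p:=|p|^2-\kF^2\quad\text{satisfies}\quad|e_p|\ge\tfrac12,\qquad\text{and}\qquad \hbar\kF=\kappa+\Oc(\hbar),\quad\kappa:=(3/4\pi)^{1/3}.
\]
Let $E_N$ be the ground state energy and $E_N^{\rm HF}$ the infimum of the energy over Slater determinants. Let $E_N^{\rm pw}$ be the energy of the determinant $\psi_{\rm pw}$ of the plane waves with momenta in $\BF$. The RPA energy of \cite{BNPSS21} is
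\[
E_N^{\rm RPA}=\hbar\kappa\sum_{k\in\Sc}|k|\Big(\frac1\pi\int_0^\infty\log\big[1+2\pi\kappa\hat V(k)(1-u\arctan u^{-1})\big]\di u-\frac\pi2\kappa\hat V(k)\Big).
\]
The argument of the logarithm is positive for all $u\geq 0$ exactly when
\begin{equation}\label{L}
1+2\pi\kappa\hat V(k)>0\qquad\text{for all }k\ne0 .
\end{equation}

Condition \eqref{L} has a meaning in Thomas--Fermi theory. Write $\langle\cdot\rangle$ for the average over $\mathbb T^3$. For $\varrho\ge0$ with $\langle\varrho\rangle=1$, put $\hat\varrho(k)=\langle\varrho e^{-ik\cdot x}\rangle$ and
\[
\mathcal T(\varrho)=\tfrac35\kappa^2\langle\varrho^{5/3}-1\rangle,\qquad\mathcal V(\varrho)=\tfrac12\sum_{k\in\Sc}\hat V(k)|\hat\varrho(k)|^2 .
\]
Then \eqref{L} says that the Hessian of $\mathcal T+\mathcal V$ at $\varrho\equiv1$ is positive. We call $V$ \emph{stable} if \eqref{L} holds and $\varrho\equiv1$ is the only minimizer of $\mathcal T+\mathcal V$. Every potential with $\hat V\ge0$ is stable.

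\subsection{Main Result}

We first define the terms of the expansion. Let $L_k=(\BF+k)\setminus\BF$ and $\lambda_{k,p}=e_p-e_{p-k}$, so that $\lambda_{k,p}\ge1$ on $L_k$. Set
\[
x_k(\nu)=\hbar\hat V(k)\Pi_k(\nu),\qquad\Pi_k(\nu)=\sum_{p\in L_k}\frac{2\lambda_{k,p}}{\lambda_{k,p}^2+\nu^2}.
\]
Under \eqref{L} we have $1+x_k\ge c>0$ for large $\kF$, by Lemma \ref{lindhard}. The first term is the RPA with its exact lattice sums,
\[
E_N^{(1)}=\frac{\hbar^2}2\sum_{k\in\Sc}\int_{\mathbb R}\frac{\di\nu}{2\pi}F(x_k(\nu)),\qquad F(x)=\log(1+x)-x .
\]
The higher terms are made of the free propagator and the screened interaction,
\begin{align*}
G_p(t)&=e^{-te_p}\big(1_{t>0}1_{e_p>0}-1_{t\le0}1_{e_p<0}\big),\\
W_k(t)&=\int\frac{\di\nu}{2\pi}\frac{e^{i\nu t}\,\hbar\hat V(k)}{1+x_k(\nu)}=:\hbar\hat V(k)\delta(t)+w_k(t).
\end{align*}
A \emph{diagram of order $j\ge2$} consists of two pieces of data:
\begin{itemize}
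\item an ordered list of $r\ge1$ loops with $m_1,\dots,m_r\ge3$ numbered vertices, where $\sum_i(m_i-2)=2j-2$;
\item a pairing of all the vertices which makes the resulting graph connected.
\end{itemize}
Each vertex $i$ carries a time $t_i\in\mathbb R$ and a momentum $k_i\in\Sc$. A pair $\{i,i'\}$ gives the factor $-\delta_{k_i+k_{i'},0}W_{k_i}(t_i-t_{i'})$. A loop with vertices $1,\dots,m$ gives, with $t_{m+1}=t_1$, the factor
\[
-\frac1m\,\delta_{k_1+\dots+k_m,0}\sum_{p\in\Z^3}\prod_{i=1}^mG_{p+k_1+\dots+k_i}(t_{i+1}-t_i).
\]
The \emph{value} of the diagram is the product of these factors, summed over the $k_i$ and integrated over all times but one, which is set to zero. The integral converges absolutely (Section \ref{sec:diag}). We define
\[
E_N^{(j)}=-\hbar^2\sum_{\text{diagrams of order }j}\frac{1}{r!}\,\text{value}.
\]
For example, $E_N^{(2)}$ consists of one loop of length four with two screened lines, and of two triangles joined by three screened lines. It contains the second--order exchange term of \cite{GB57}.

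\begin{thm}[Main Result]\label{main}
Let $V$ be stable. For large $\kF$ the ground state of $H_N$ is unique and $E_N^{\rm HF}=E_N^{\rm pw}$. For every $n\ge1$ and $\varepsilon>0$,
\begin{equation}\label{expansion}
E_N=E_N^{\rm pw}+\sum_{j=1}^nE_N^{(j)}+\Oc(\hbar^{n+2-\varepsilon}).
\end{equation}
Moreover, $E_N^{(1)}=E_N^{\rm RPA}+\Oc(\hbar^{4/3-\varepsilon})$, and $E_N^{(j)}=\Oc(\hbar^{j+1-\varepsilon})$ for $j\ge2$.
\end{thm}

The second theorem separates the roles of the local and of the global stability condition. We write $\Oc(\hbar^\infty)$ for a quantity which is $\Oc(\hbar^m)$ for every $m$.

\begin{thm}[Range of Validity]\label{range}
(i) Assume only \eqref{L}. There are normalized vectors $\psi_N$ and numbers $\widetilde E_N$ such that
\[
\|(H_N-\widetilde E_N)\psi_N\|=\Oc(\hbar^\infty),
\]
and $\widetilde E_N$ has the expansion \eqref{expansion}. In $\psi_N$ all particles outside $\BF$ and all holes lie within distance $\log\kF$ of the Fermi surface.

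(ii) If $\varrho\equiv1$ does not minimize $\mathcal T+\mathcal V$, then $E_N\le E_N^{\rm HF}\le E_N^{\rm pw}-cN$ for some $c>0$ and large $\kF$. This happens for some potentials which satisfy \eqref{L}.
\end{thm}

The condition proposed in \cite{BNPSS21} thus gives a state which is stationary for times longer than any power of $N$, and whose energy obeys the RPA. Stability makes this state the ground state. Along a ray $sV$, $s>0$, there is a threshold $s_*\in(0,\infty]$ such that Theorem \ref{main} applies for $s<s_*$ and Theorem \ref{range}(ii) for $s>s_*$ (see Appendix \ref{app:HF}). So the range of validity of \eqref{expansion} is determined up to one value of the coupling.

We do not treat the threshold itself, and we do not compute the correlation energy of the inhomogeneous phase. The volume is fixed and singular potentials are excluded, so the Coulomb result of \cite{CHN24} is not contained in ours. We do not claim that the series converges or that the bounds on $E_N^{(j)}$ are sharp.

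The proof has three main ingredients.
\begin{itemize}
\item \emph{A kinetic bound with the sharp constant.} We bound density fluctuations by the kinetic energy, with the compressibility of the free gas as constant (Lemma \ref{sharp}). This replaces the positivity of $\hat V$.
\item \emph{A bound for a signed measure.} The auxiliary field has a complex weight, and its normalization can be exponentially small. We exclude large fields through the Laplace transform of a signed marginal. This transform is a quantum partition function with sources, to which the kinetic bound applies (Lemma \ref{large}).
\item \emph{Smallness of the whole non--Gaussian part.} The remaining part of the fermion determinant is close to one on the entire time interval, except on an event of very small probability. A single Taylor expansion therefore suffices (Lemma \ref{taylor}).
\end{itemize}

\subsection{Sketch of the Proof}

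Constants $c,C>0$ may depend on $V$ and $n$, and $\kF$ is always large. We write $a\prec b$ if $|a|\le C_\varepsilon\kF^\varepsilon b$ for every $\varepsilon>0$. The Schatten norms are $\|\cdot\|_q$.

\paragraph{Correlation Hamiltonian.} On the fermionic Fock space let $\mathcal N$ be the particle number, $\rho_k=\sum_pa_{p+k}^*a_p$, and $\Y=\sum_{k\in\Sc}\rho_k^*\rho_k$. The $\rho_k$ are commuting multiplication operators. Put $\tilde a_p=a_p$ for $p\notin\BF$ and $\tilde a_p=a_p^*$ for $p\in\BF$, and define
\begin{equation}\label{Hcorr}
\Hz=\sum_p|e_p|\tilde a_p^*\tilde a_p,\qquad\Hc=\Hz+\frac\hbar2\sum_{k\in\Sc}\hat V(k)\big(\rho_k^*\rho_k-(\mathcal N-N)-|L_k|\big).
\end{equation}
On the $N$--particle sector $\Hc=\hbar^{-2}(H_N-E_N^{\rm pw})$. In these units the RPA energy has order $\kF$. We will use $|L_k|\le C\kF^2$ and $|\mathcal N-N|\le2\Hz$.

\paragraph{Reduction to a shell.} Section \ref{sec:kin} shows that $\Hc$ controls $\Hz+\hbar\Y$ up to an error $C\kF$. In Section \ref{sec:shell} we deduce that excitations farther than $\log\kF$ from the Fermi surface can be dropped. The problem becomes finite--dimensional.

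\paragraph{Auxiliary field.} We compute the partition function at an inverse temperature $\beta\sim\log^2\kF$. It is the Gaussian average of a determinant $\det(1+A)$, with $A$ linear in the field (Section \ref{sec:field}). The term $-\frac12\tr A^2$ of the logarithm yields $E_N^{(1)}$ and screens the covariance. What is left is the regularized determinant
\[
{\det}_3(1+A)=\det(1+A)\,e^{-\tr A+\frac12\tr A^2}.
\]

\paragraph{Expansion.} For typical fields $\tr A^m\prec\hbar^{m/2-1}$ when $m\ge3$ (Section \ref{sec:kernel}). Atypical fields are removed in Section \ref{sec:large}, and the diagrams are extracted in Section \ref{sec:diag}. Comparing the partition functions at $\beta$ and $2\beta$ isolates the ground state.

\section{Kinetic Estimates}\label{sec:kin}

The goal of this section is the following lemma.

\begin{lem}[A--Priori Estimates]\label{apriori}
On the sectors with $|\mathcal N-N|\le\kF^{9/4}$ we have
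\begin{equation}\label{Ybound}
\Y\le\big(4\pi\kF+o(\kF)\big)\Hz+C\kF^2+\kF^{-5}\Y^2 .
\end{equation}
If $V$ is stable, then on the same sectors
\begin{equation}\label{coercive}
\Hc\ge c(\Hz+\hbar\Y)-C\kF .
\end{equation}
\end{lem}

We first prove one--body versions. Let $0\le\gamma\le1$ be an operator on $\ell^2(\Z^3)$ with finite trace and kinetic energy. Let $P$ be the projection onto $\BF$. As in \cite{FLLS13}, we work with $Q=\gamma-P$. Put $q_p=|Q_{p,p}|$ and
\[
K(\gamma)=\tr eQ=\sum_p|e_p|q_p,\qquad Y(\gamma)=\sum_{k\in\Sc}|\tr e^{ik\cdot x}\gamma|^2 .
\]
From $0\le\gamma\le1$ we get $\sum_{p'}|Q_{p',p}|^2\le q_p$. We also get $|Q_{p',p}|\le\frac12(q_p+q_{p'})$ if $p$ and $p'$ lie on the same side of the Fermi surface.

\begin{lem}[Rough Bound]\label{rough}
Let $K=K(\gamma)\le\kF^5$ and fix $k\in\Z^3$. Then $\sum_p|Q_{p+k,p}|\prec\sqrt{\kF K}$. If $k\ne0$ and $1\le\Lambda\le\kF$, then $\sum_{|p\cdot k|\le\Lambda}|Q_{p+k,p}|\prec\sqrt{\Lambda K}$.
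\end{lem}

\begin{proof}
We begin with the second bound. If $p$ and $p+k$ lie on opposite sides, we argue as in \cite{HPR20}. Then $\lambda:=|e_p|+|e_{p+k}|=|2p\cdot k+|k|^2|$. For each value of $p\cdot k$ there are at most $\lambda$ possible values of $e_p$, and hence $\prec\lambda$ points $p$ by Lemma \ref{circle}. Thus these terms contribute at most
\[
\Big(\sum\lambda^{-1}\Big)^{1/2}\Big(\sum\lambda|Q_{p+k,p}|^2\Big)^{1/2}\prec\sqrt{\Lambda K}.
\]
The other terms are bounded by the sum of $q_p$ over $|p\cdot k|\le\Lambda+|k|^2$. If $K\le\Lambda$, this sum is at most $2K\le2\sqrt{\Lambda K}$. Otherwise let $E=\sqrt{K/\Lambda}$. By Lemma \ref{circle} the points with $|e_p|\le E$ contribute $\prec E\Lambda$, and the others contribute at most $K/E$.

For the first bound repeat the argument with $E=\sqrt{K/\kF}\le\kF^2$. All points which have to be counted satisfy $|p|\le C\kF$, so $\Lambda$ is replaced by $C\kF$. For $k=0$, count them using any fixed direction.
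\end{proof}

The next proof uses a double commutator which is nearly constant, like the Schwinger term of the Luttinger model \cite{ML65}. Momenta near the equator are treated separately, as in \cite{BNPSS21}.

\begin{lem}[Sharp Bound]\label{sharp}
If $K(\gamma)\le\kF^{9/2}$, then $Y(\gamma)\le(4\pi\kF+o(\kF))K(\gamma)$, uniformly in $\gamma$.
\end{lem}

\begin{proof}
Let $K=K(\gamma)$. By duality it suffices to bound $|\tr\varphi Q|^2$ for real functions $\varphi=\sum_{k\in\Sc}\varphi_ke^{ik\cdot x}$ with $\sum|\varphi_k|^2=1$. Take a smooth even function $0\le\chi\le1$ which vanishes on $[-1,1]$ and equals one outside $[-2,2]$. With $\Lambda=\kF^{9/10}$ and $\lambda=e_{p+k}-e_p$, define matrices by
\[
\tilde\varphi_{p+k,p}=\varphi_k\,\chi(\lambda/\Lambda),\qquad B_{p+k,p}=\varphi_k\,\chi(\lambda/\Lambda)/\lambda .
\]
Then $\tilde\varphi^*=\tilde\varphi$, $B^*=-B$ and $[e,B]=\tilde\varphi$. Lemma \ref{rough} gives
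\begin{equation}\label{equator}
\tr(\varphi-\tilde\varphi)Q\prec\sqrt{\Lambda K}.
\end{equation}

Let $\gamma_s=e^{sB}\gamma e^{-sB}$ and $K(s)=K(\gamma_s)\ge0$. Then
\[
K'(s)=\tr\tilde\varphi(\gamma_s-P),\qquad K''(s)=\tr[\tilde\varphi,B]\gamma_s .
\]
As long as $K(s)\le\kF^5$, Lemma \ref{rough} gives $K'(s)\prec\sqrt{\kF K(s)}$. Hence $K(s)\prec K$ for $|s|\le\sqrt{K/\kF}$.

Under a bounded shift of $p$, the entries of $\tilde\varphi$ change by $\Oc(\Lambda^{-1})$ and those of $B$ by $\Oc(\Lambda^{-2})$. The entries of $B$ are $\Oc(\Lambda^{-1})$. So $[\tilde\varphi,B]$ has finitely many non--zero diagonals, with entries $\Oc(\Lambda^{-2})$. For $s$ as above,
\[
\tr[\tilde\varphi,B](\gamma_s-P)\prec\Lambda^{-2}\sqrt{\kF K}\le\kF^{19/20}.
\]
In $\tr[\tilde\varphi,B]P$ the terms with $p,p+k\in\BF$ cancel in pairs. By Lemma \ref{lindhard},
\[
\tr[\tilde\varphi,B]P=\sum_k|\varphi_k|^2\sum_{p+k\in L_k}\frac{2\chi(\lambda/\Lambda)^2}{\lambda}\le\max_{k\in\Sc}\Pi_k(0)=2\pi\kF+o(\kF).
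\]
Thus $0\le K+sK'(0)+\frac12Ds^2$ for $|s|\le\sqrt{K/\kF}$, where $D=2\pi\kF+o(\kF)$. The choices $s=\pm\sqrt{2K/D}$ give $|\tr\tilde\varphi Q|\le\sqrt{2DK}$. Adding \eqref{equator} proves the claim.
\end{proof}

\begin{lem}[One--Body Stability]\label{onebody}
If $V$ is stable and $|\tr\gamma-N|\le\kF^{9/4}$, then
\[
K(\gamma)+\frac\hbar2\sum_{k\in\Sc}\hat V(k)|\tr e^{ik\cdot x}\gamma|^2\ge c\big(K(\gamma)+\hbar Y(\gamma)\big).
\]
\end{lem}

\begin{proof}
For $K=K(\gamma)\le\kF^{9/2}$ this follows from Lemma \ref{sharp} and \eqref{L}.

For larger $K$ we use coherent states \cite{Lie81}. Let $g$ be a real, even, $L^2$--normalized bump function of width $\kF^{-1/2}$, and consider the functions $g(x-y)e^{ip\cdot(x-y)}$ with $y\in\mathbb T^3$, $p\in\mathbb R^3$. They resolve the identity with the measure $(2\pi)^{-3}\di y\,\di p$, and the expectation of $\gamma$ in each of them lies in $[0,1]$. Let $N'=\tr\gamma$, and let $\varrho$ be the density of $\gamma$, convolved with $g^2$ and normalized to $\langle\varrho\rangle=1$. The bathtub principle in $p$ gives
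\[
\tr(-\Delta)\gamma\ge N'^{5/3}\big(\tfrac35\kappa^2+\mathcal T(\varrho)\big)-N'\|\nabla g\|^2,\qquad N'\|\nabla g\|^2\le C\kF^4 .
\]
Also $\sum_{p\in\BF}|p|^2=\frac35\kappa^2N^{5/3}+\Oc(\kF^4)$, and the convolution changes $|\hat\varrho(k)|$ by $\Oc(\kF^{-1})$. Hence
\[
K\ge N'^{5/3}\mathcal T(\varrho)-C\kF^{17/4},\qquad\hbar|\tr e^{ik\cdot x}\gamma|^2=N'^{5/3}|\hat\varrho(k)|^2+\Oc(\kF^{17/4}).
\]
Now apply Lemma \ref{TF}. The errors are $o(K)$, since $K\ge\kF^{9/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{apriori}]
We localize in the variables $\Xi=(\Re\rho_k,\Im\rho_k)_{k\in\Sc}$. Let $\chi\in C_c^\infty(\mathbb R^{2|\Sc|})$ be real with $\int\chi^2=1$, and put $\chi_y=\kF^{-|\Sc|}\chi((\Xi-y)/\kF)$. These are symmetric functions of the positions, and $\int\chi_y^2\,\di y=1$. For $\psi$ in one of the given sectors, the IMS formula yields
\[
0\le\int\langle\chi_y\psi,\Hz\chi_y\psi\rangle\di y-\langle\psi,\Hz\psi\rangle\le CN\kF^{-2}\|\psi\|^2\le C\kF\|\psi\|^2 .
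\]
Let $\gamma_y$ be the one--body density matrix of the normalized vector $\chi_y\psi$. In that state the expectation of $\Hz$ is $K(\gamma_y)$, and the expectation of $\rho_k^*\rho_k$ is $|\tr e^{ik\cdot x}\gamma_y|^2+\Oc(\kF^2)$. Applying Lemma \ref{onebody} to $\gamma_y$ and integrating over $y$ proves \eqref{coercive}.

Next, every $\gamma$ satisfies $Y\le(4\pi\kF+o(\kF))K+\kF^{-5}Y^2$. This is trivial if $Y\ge\kF^5$, and also if $Y\le\kF^5$ and $K\ge\kF^{9/2}$. The remaining case is Lemma \ref{sharp}. Since $Y(\gamma_y)^2$ is at most the expectation of $\Y^2$, we obtain \eqref{Ybound} in the same way.
\end{proof}

\section{Localization near the Fermi Surface}\label{sec:shell}

Let $\sh=\{p\in\Z^3:||p|-\kF|\le\log\kF\}$, so that $d:=|\sh|\prec\kF^2$. Let $\Pb$ be the projection onto the states annihilated by all $\tilde a_p$ with $p\notin\sh$. Its range is the Fock space $\mathcal F_\sh$ over $\ell^2(\sh)$, with the core $\BF\setminus\sh$ filled. Write $\rho_k^\sh=\Pb\rho_k\Pb$. The interaction in \eqref{Hcorr} is normal ordered up to a constant, so on $\mathcal F_\sh$
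\begin{equation}\label{Hs}
\Hc_\sh:=\Pb\Hc\Pb=\sum_{p\in\sh}e_p'a_p^*a_p+\frac\hbar2\sum_{k\in\Sc}\hat V(k):\!\rho_k^{\sh*}\rho_k^\sh\!:-\,\mathfrak e .
\end{equation}
Here the colons put all $a^*$ to the left of all $a$, and $e_p'=e_p-\hbar\sum_{k\in\Sc}\hat V(k)1_{p+k\in\BF\setminus\sh}$ includes the exchange with the core. Since the expectation in $\psi_{\rm pw}$ vanishes,
\begin{equation}\label{const}
\mathfrak e=\sum_{p\in\sh\cap\BF}e_p'-\frac\hbar2\sum_{k\in\Sc}\hat V(k)n_k,\qquad n_k=\#\{p:\ p,\,p+k\in\sh\cap\BF\}.
\end{equation}
Let $E$ and $E_\sh$ be the lowest eigenvalues of $\Hc$ and $\Hc_\sh$ in the $N$--particle sector. Then $E\le E_\sh\le0$.

\begin{lem}[Reduction to a Shell]\label{shell}
(i) Assume \eqref{L}. With $\hat V_+=\max\{\hat V,0\}$, we have on $\mathcal F_\sh$
\begin{equation}\label{coercives}
\Hc_\sh\ge c\,\Hz+\frac\hbar2\sum_{k\in\Sc}\big(\hat V_+(k)+c\big)\rho_k^{\sh*}\rho_k^\sh-C\kF .
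\end{equation}
Every normalized $N$--particle ground state $\psi$ of $\Hc_\sh$ satisfies $\|(\Hc-E_\sh)\psi\|=\Oc(\hbar^\infty)$.

(ii) Let $V$ be stable. Every normalized $N$--particle ground state $\psi$ of $\Hc$ satisfies
\[
\|(1-\Pb)\psi\|=\Oc(\hbar^\infty),\qquad\langle\Pb\psi,(\Hc-E)\Pb\psi\rangle=\Oc(\hbar^\infty).
\]
\end{lem}

\begin{proof}
Let $R=\max_{k\in\Sc}|k|$. On vectors $\rho_k\Pb\psi$, only the terms of $\rho_l$ with momenta within distance $\log\kF+2R$ of the Fermi surface act non--trivially. There are $\prec\kF^2$ of them, so $\Pb\Y^2\Pb\prec\kF^4\,\Pb\Y\Pb$. The last term of \eqref{Ybound} can therefore be absorbed:
\[
\Pb\Y\Pb\le\big(4\pi\kF+o(\kF)\big)\Hz+C\kF^2\qquad\text{on }\mathcal F_\sh .
\]
Write $\hat V=(\hat V_++c)-(\hat V_-+c)$ in \eqref{Hcorr}. For the first part use $\Pb\rho_k^*\rho_k\Pb\ge\rho_k^{\sh*}\rho_k^\sh$. For the second part use the last display and $2\pi\kappa\max_\Sc\hat V_-<1$. This proves \eqref{coercives}.

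Now let $\psi$ be as in (ii). We use the pull--through identity
\[
[a_p,\Hc]=e_pa_p+\hbar\sum_{k\in\Sc}\hat V(k)\rho_ka_{p+k}
\]
and its adjoint. For $||p|-\kF|>R$ they give
\[
\big(\Hc-E+|e_p|+\Oc(\hbar)\big)\tilde a_p\psi=\mp\hbar\sum_{k\in\Sc}\hat V(k)\rho_{\pm k}\,\tilde a_{p+k}\psi .
\]
Take the scalar product with $\xi=\tilde a_p\psi$ and apply \eqref{coercive} in the sectors $N\pm1$. If $||p|-\kF|$ exceeds a large constant, we find
\[
c\hbar\sum_k\|\rho_k\xi\|^2+\tfrac12|e_p|\,\|\xi\|^2\le C\hbar\sum_k\|\rho_k\xi\|\sum_l\|\tilde a_{p+l}\psi\| .
\]
Therefore $\|\tilde a_p\psi\|^2\le C\kF^{-2}\sum_{l\in\Sc}\|\tilde a_{p+l}\psi\|^2$. Let $U(r)$ be the sum of $\|\tilde a_p\psi\|^2$ over $||p|-\kF|\ge r$. Then $U(r)\le C\kF^{-2}U(r-R)$ for $r\ge C$, and $U(0)\le2N$. Iterating $c\log\kF$ times, we get
\begin{equation}\label{agmon}
U(\tfrac12\log\kF)=\Oc(\hbar^\infty).
\end{equation}
The same argument, with \eqref{Hs} and \eqref{coercives}, proves \eqref{agmon} for $\psi$ as in (i).

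The operator $\mathbb W=\Hc-\Hz$ has norm at most $C\kF^5$ in the $N$--particle sector. In case (ii), $\|(1-\Pb)\psi\|^2\le U(\log\kF)$ and $\Pb(\Hc-E)\Pb\psi=-\Pb\mathbb W(1-\Pb)\psi$. In case (i), let $\Pb'$ be the analogue of $\Pb$ for the shell of half the width. Then $(1-\Pb)\mathbb W\Pb'=0$, so $(\Hc-E_\sh)\psi=(1-\Pb)\mathbb W(1-\Pb')\psi$. Both claims follow from \eqref{agmon}.
\end{proof}

\section{Auxiliary Field Representation}\label{sec:field}

In Sections \ref{sec:field}--\ref{sec:diag} we assume only \eqref{L}. We use the discrete--time Hubbard--Stratonovich transformation familiar from \cite{BSS81}, with factors linear in the field. Let
\[
\beta\in\{\beta_0,2\beta_0\},\qquad\beta_0=\lceil\log^2\kF\rceil,\qquad\tau=\lceil\kF^\ell\rceil^{-1},\qquad M=\beta/\tau .
\]
The number $\ell$ will be fixed at the end. Exponents $C$ in $\kF^C$ never depend on $\ell$. Note that $e^{-c\beta}=\Oc(\hbar^\infty)$ and $\beta\log\tau^{-1}\prec1$. Times $t$ run over $\tau\Z/\beta\Z$, and frequencies $\nu$ over $\frac{2\pi}\beta\Z\cap(-\frac\pi\tau,\frac\pi\tau]$.

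For each pair $\pm k\in\Sc$ take the two functions $\sqrt2\cos(k\cdot x)$ and $\sqrt2\sin(k\cdot x)$. Denote their compressions to $\ell^2(\sh)$ by $f_a$. Put $v_a=\hat V(k)$, $X_a=\di\Gamma(f_a)$ and $\zeta_a=\sqrt{-\hbar v_a}$, which is real or imaginary. Then $\sum_k\hat V(k)\rho_k^{\sh*}\rho_k^\sh=\sum_av_aX_a^2$, and the same holds with normal ordering. With independent standard Gaussians $\xi_a(t)$ and $u=e^{-\tau e'}$, define
\[
\phi(t)=\tau^{-1/2}\sum_a\zeta_a\xi_a(t)f_a,\qquad Z(\xi)=e^{\beta\mathfrak e}\det\Big(1+\prod_tu^{1/2}\big(1-\tau\phi(t)\big)u^{1/2}\Big).
\]
Later times stand to the left in the product. We write $\phi_k(t)$ for the coefficient of the compressed $e^{ik\cdot x}$ in $\phi(t)$.

On $\mathbb C^M\otimes\ell^2(\sh)$ let $\sigma$ be the antiperiodic shift by one time step, and set
\[
\mathsf G=\tau(1-\sigma u)^{-1}\sigma u,\qquad A=A(\xi)=\mathsf G^{1/2}\phi\,\mathsf G^{1/2}.
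\]
The matrix $\mathsf G$ is diagonal in $p$ and in the antiperiodic frequencies $\omega$, and any diagonal square root will do. Its eigenvalues satisfy
\begin{equation}\label{Gbound}
|\mathsf G_p(\omega)|=\tau\,|e^{\tau(e_p'+i\omega)}-1|^{-1}\le C(|e_p|+|\omega|)^{-1},\qquad|\omega|\le\pi/\tau .
\end{equation}
Expanding in a geometric series, we see that its kernel is $\tau G_p^\beta(t-t')$, where $G_p^\beta(t)=\sum_{r\in\Z}(-1)^rG_p(t+r\beta)$ with $e_p$ replaced by $e_p'$.

\begin{lem}[Partition Function]\label{field}
There is a self--adjoint operator $\Hc_\tau$ on $\mathcal F_\sh$ such that
\[
\|\Hc_\tau-\Hc_\sh\|\le\tau\kF^C,\qquad\tr e^{-\beta\Hc_\tau}=\E Z(\xi).
\]
It commutes with $\mathcal N$, depends continuously on $\hat V$, and does not depend on $\beta$. Moreover, there is a centered Gaussian measure $\E_*$, with covariance at most $C$, such that for every event $\mathcal M$
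\begin{equation}\label{tilt}
\E[Z1_{\mathcal M}]=Z_1\,\E_*\big[{\det}_3(1+A)1_{\mathcal M}\big],\qquad\log Z_1=-\beta\hbar^{-2}E_N^{(1)}+\Oc(\tau\kF^C).
\end{equation}
Its two--point function is
\begin{equation}\label{cov}
\E_*\phi_k(t)\phi_l(0)=-\delta_{k+l,0}\big(\hbar\hat V(k)\tau^{-1}1_{t=0}+w_k^\tau(t)\big),
\end{equation}
where $|w_k^\tau(0)|\le\kF^C$, and $w_k^\tau(t)=w_k(t)+\Oc(\tau\kF^C)$ for $0<|t|\le\beta/2$.
\end{lem}

\begin{proof}
\textbf{Transfer operator.} Let $\Gamma(T)$ act as $T^{\otimes m}$ on $m$ particles. It is multiplicative, and $\tr\Gamma(T)=\det(1+T)$. For a complex vector $j=(j_a)$ define
\[
\mathsf T(j)=e^{\tau\mathfrak e}\,\E\,\Gamma\Big(u^{1/2}\Big(1-\sqrt\tau\sum_a\zeta_a(\xi_a+j_a)f_a\Big)u^{1/2}\Big).
\]
Independence in time gives, for every complex field $J$,
\begin{equation}\label{sources}
\E Z(\xi+J)=\tr\prod_t\mathsf T(J(t)).
\end{equation}
We have $\Gamma(1+T)=\sum_m\frac1{m!}:\!\di\Gamma(T)^m\!:$, and the $m$--th term has norm at most $(d\|T\|)^m/m!$. Odd Gaussian moments vanish and $\zeta_a^2=-\hbar v_a$. Comparing with \eqref{Hs}, we obtain
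\begin{align}
\mathsf T(j)&=1-\tau\Hc_\sh-\sqrt\tau\sum_a\zeta_aj_aX_a+\Oc\big(\kF^C\tau(\tau+|j|^2)\big)&&\text{if }d\sqrt\tau|j|\le1,\label{Tsmall}\\
\|\mathsf T(j)\|&\le C\exp(Cd\sqrt\tau|j|)&&\text{for all }j.\label{Tlarge}
\end{align}
The operator $\mathsf T(0)$ is self--adjoint, because only the real numbers $\zeta_a^2$ enter. We define $\Hc_\tau=-\tau^{-1}\log\mathsf T(0)$.

\paragraph{Gaussian part.} The determinant in $Z(\xi)$ equals
\[
\det\big(1-\sigma u(1-\tau\phi)\big)=\prod_{p\in\sh}(1+e^{-\beta e_p'})\,\det(1+A).
\]
Since $0\notin\Sc$, we have $\tr A=0$. Put
\[
P_k(t)=-\sum_pG^\beta_{p+k}(t)G^\beta_p(-t),\qquad x_k^\tau(\nu)=\hbar\hat V(k)\,\tau\sum_te^{-i\nu t}P_k(t),
\]
where $p$ and $p+k$ lie in $\sh$. By the symmetry $p\mapsto-p$, the function $P_k$ is even in $t$ and in $k$, so $x_k^\tau$ is real. With the unitary Fourier transform in time,
\[
\tr A^2=\sum_{a,\nu}x^\tau_{k(a)}(\nu)|\hat\xi_a(\nu)|^2 .
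\]
Up to $\Oc(\hbar^\infty)$ we have $P_k(0)=-n_k$, and $P_k(t)=\sum_{p\in L_k}e^{-\lambda_{k,p}|t|}$ for $0<|t|\le\beta/2$. Summing over $t$ gives $x_k^\tau(\nu)=x_k(\nu)+\Oc(\tau\kF^C)$, uniformly in $\nu$. In particular $1+x_k^\tau\ge c$.

Let $\E_*$ be the standard Gaussian measure multiplied by $e^{-\frac12\tr A^2}$ and normalized. Then the first identity in \eqref{tilt} holds with
\[
\log Z_1=\beta\mathfrak e+\sum_{p\in\sh}\log(1+e^{-\beta e_p'})-\frac12\sum_{k,\nu}\log(1+x_k^\tau(\nu))=-\frac12\sum_{k,\nu}F(x_k^\tau(\nu))+\Oc(\hbar^\infty).
\]
In the last step we used \eqref{const} and $\sum_\nu x_k^\tau(\nu)=\beta\hbar\hat V(k)P_k(0)$. The left side of \eqref{cov} equals
\[
-\delta_{k+l,0}\,\frac{\hbar\hat V(k)}\beta\sum_\nu e^{i\nu t}\Big(1-x_k^\tau+\frac{(x_k^\tau)^2}{1+x_k^\tau}\Big).
\]
The first two terms of this sum are explicit in $t$.

It remains to treat $g(x)=F(x)$ and $g(x)=x^2/(1+x)$, which vanish to second order at $x=0$. Using $|x_k(\nu)|\le\kF^C/(1+\nu^2)$, we get
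\[
\frac1\beta\sum_\nu|g(x_k^\tau)-g(x_k)|\le\tau\kF^C .
\]
Including the frequencies outside $(-\pi/\tau,\pi/\tau]$ costs no more. By Lemma \ref{lindhard}, the Fourier transform of $g(x_k)$ is bounded by $\kF^Ce^{-c|t|}$. Poisson summation therefore replaces $\beta^{-1}\sum_\nu e^{i\nu t}$ by $\int\frac{\di\nu}{2\pi}e^{i\nu t}$, with an error $\Oc(\hbar^\infty)$ for $|t|\le\beta/2$. This proves \eqref{tilt} and \eqref{cov}.
\end{proof}

\section{Bounds on the Kernel}\label{sec:kernel}

We use the following facts about a centered Gaussian vector $\xi$ with covariance at most $C$. The constants do not depend on the dimension.
\begin{itemize}
\item[(G1)] For polynomials $f$ of degree at most $m$, all $L^r$ norms with $1\le r<\infty$ are equivalent. For $s\ge2$, the event $|f|>s\|f\|_{L^2}$ has probability at most $\exp(-c_ms^{2/m})$ \cite[Chapters 5--6]{Jan97}.
\item[(G2)] $\operatorname{Var}f\le C\,\E|\nabla f|^2$. If a closed set $\mathcal A$ has probability at least $\frac12$, then the event $\operatorname{dist}(\xi,\mathcal A)>r$ has probability at most $2e^{-cr^2}$ \cite{Led01}.
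\item[(G3)] If a matrix $A$ is linear in $\xi$ and $q\in\mathbb N$, then
$\E\|A\|_{2q}^{2q}\le C_q\big(\tr(\E AA^*)^q+\tr(\E A^*A)^q\big)$.
This is the non--commutative Khintchine inequality \cite{LP86,Buc01}.
\end{itemize}
We split every real field orthogonally as $h=h'+h''$, where $h'$ contains the frequencies $|\nu|\le\kF^{5/4}$.

\begin{lem}[Schatten Norms]\label{schatten}
For every real field $h$, with Euclidean norm $|h|$,
\begin{equation}\label{det}
\|A(h)\|_2^2\prec|h|^2,\qquad\|A(h'')\|_2^2\prec\kF^{-1/4}|h''|^2,\qquad\|A(h)\|_3^3\prec\hbar|h|^3 .
\end{equation}
Under $\E_*$ we have $\E_*\|A\|_3^3\prec1$. For all fixed $r<\infty$ and integers $m\ge4$,
\begin{equation}\label{moments}
\big(\E_*\|A\|_m^{mr}\big)^{1/r}\prec\hbar^{m/2-1},\qquad\big(\E_*|\tr A^3|^r\big)^{1/r}\prec\hbar^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
For $k\in\Sc$ let $A_k$ be the part of $A(h)$ which shifts the momentum by $k$. Its singular values are those of the blocks $A_{k,p}=\mathsf G_{p+k}^{1/2}\phi_k\mathsf G_p^{1/2}$. By \eqref{Gbound},
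\[
\frac1\beta\sum_\omega|\mathsf G_{p+k}(\omega+\nu)|\,|\mathsf G_p(\omega)|\le\frac{C\log\tau^{-1}}{|e_p|+|e_{p+k}|+|\nu|}.
\]
Since $\tau\sum_t|\phi_k(t)|^2\le C\hbar|h|^2$, this gives
\[
\|A_{k,p}\|_2^2\prec\frac{\hbar|h|^2}{|e_p|+|e_{p+k}|}.
\]
For $h''$ the denominator can be replaced by $\kF^{5/4}$, and $d\prec\kF^2$ gives the second bound in \eqref{det}. On $\sh$ we have $|e_p|\prec\kF$. By Lemma \ref{circle}, each pair of values $(e_p,e_{p+k})$ is taken $\prec1$ times. Hence
\[
\sum_p(|e_p|+|e_{p+k}|)^{-1}\prec\kF,\qquad\sum_p(|e_p|+|e_{p+k}|)^{-3/2}\prec\kF^{1/2}.
\]
Together with $\|A_{k,p}\|_3\le\|A_{k,p}\|_2$, this proves the other two bounds in \eqref{det}.

The covariance of $\E_*$ is bounded, so $\E_*AA^*\le C\,\E AA^*$, and likewise for $A^*A$. The standard field is independent at different times, and $\beta^{-1}\sum_\omega|\mathsf G_p(\omega)|\prec1$. Therefore
\[
\E_*AA^*+\E_*A^*A\prec\hbar\,|\mathsf G| .
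\]
Now $\tr|\mathsf G|\prec d\prec\kF^2$. For $q\ge2$ we have $\tr|\mathsf G|^q\prec\sum_{p\in\sh}|e_p|^{-1}\prec\kF$, again by Lemma \ref{circle}. By (G3),
\[
\E_*\|A\|_2^2\prec\kF,\qquad\E_*\|A\|_{2q}^{2q}\prec\hbar^{q-1}\quad(q\ge2).
\]
The inequality $\|A\|_m^{2m}\le\|A\|_{m-1}^{m-1}\|A\|_{m+1}^{m+1}$ and (G1) give $\E_*\|A\|_3^3\prec1$ and the first bound in \eqref{moments}.

Finally, $\tr A^3$ is odd, so it has mean zero. Its derivative in the direction $h$ is $3\tr A^2A(h)\prec\|A\|_4^2|h|$. By (G2), $\E_*|\tr A^3|^2\prec\hbar$, and (G1) gives the higher moments.
\end{proof}

\section{Controlling Large Fields}\label{sec:large}

Let $\mathcal M=\{|\xi'|^2\le\kF^{3/2}\}$. The space of the fields $\xi'$ has dimension $d'\le C\beta\kF^{5/4}$. In particular $\mathcal M^c$ has $\E_*$--probability at most $\exp(-c\kF^{3/2})$.

\begin{lem}[Large Fields]\label{large}
We have
\begin{equation}\label{large1}
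\big|\E[Z1_{\mathcal M^c}]\big|\le\exp(-c\kF^{3/2})
\end{equation}
and, for every $\varepsilon>0$,
\begin{equation}\label{large2}
\E_*\big[|{\det}_3(1+A)|^21_{\mathcal M}\big]\le\exp(C_\varepsilon\kF^\varepsilon).
\end{equation}
\end{lem}

In \eqref{large1} the absolute value stands outside the expectation. The proof uses the cancellations in the integral over $\xi''$.

\begin{proof}
\textbf{Proof of \eqref{large1}.} By \eqref{coercives} and completion of the square in each $X_a$,
\begin{align*}
\tau\Hc_\sh+\sqrt\tau\sum_a\Re(\zeta_aj_a)X_a&\ge c\tau\Hz-C\tau\kF-\sum_a\frac{(\Re\zeta_aj_a)^2}{2\hbar(\max\{v_a,0\}+c)}\\
&\ge c\tau\Hz-C\tau\kF-C|\Re j|^2-\tfrac{1-c}2|\Im j|^2 .
\end{align*}
For the last line, note that $(\Re\zeta_aj_a)^2$ equals $\hbar|v_a|(\Re j_a)^2$ if $v_a<0$, and $\hbar v_a(\Im j_a)^2$ if $v_a>0$. If $d\sqrt\tau|j|\le1$, then \eqref{Tsmall} and $1+X\le e^X$ give, with new constants,
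\[
\mathsf T(j)^*\mathsf T(j)\le\exp\big(-2c\tau\Hz+C\tau\kF+C|\Re j|^2+(1-c)|\Im j|^2\big).
\]
We have $\tr e^{-c\beta\Hz}\le(1+e^{-c\beta/2})^d\le2$ on $\mathcal F_\sh$. Comparison of eigenvalues therefore yields
\begin{equation}\label{TM}
\|\mathsf T(j)\|_M\le2^{1/M}\exp\big(C\tau\kF+C|\Re j|^2+\tfrac{1-c}2|\Im j|^2\big).
\end{equation}
If $d\sqrt\tau|j|\ge1$, then \eqref{Tlarge} gives $\|\mathsf T(j)\|_M\le2^{d/M}\|\mathsf T(j)\|\le\exp(Cd^2\tau|j|^2)$. So \eqref{TM} holds in this case too.

Let $g(y)$ be the standard Gaussian density of $\xi'$ at $y$, multiplied by the average of $Z(y+\xi'')$ over $\xi''$. It is a Gaussian times a polynomial, and need not be positive. For $J$ in the complexified space of low frequencies,
\[
\hat g(J):=\int g(y)e^{J\cdot y}\di y=e^{J\cdot J/2}\,\E Z(\xi+J).
\]
By \eqref{sources}, \eqref{TM} and H\"older's inequality for traces,
\[
|\hat g(J)|\le2\exp\big(C\beta\kF+C|\Re J|^2-\tfrac c2|\Im J|^2\big).
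\]
We invert the Laplace transform by integrating over $\Im J$, with $\Re J=y/(2C)$. This gives
\[
|g(y)|\le C^{d'}\exp(C\beta\kF-c|y|^2).
\]
Integration over $|y|^2>\kF^{3/2}$ proves \eqref{large1}, since $d'+\beta\kF=o(\kF^{3/2})$.

\paragraph{Proof of \eqref{large2}.} Let $\Phi(s)=s^3/(1+s)\le\min\{s^2,s^3\}$. For complex $z$ we have $|(1+z)e^{-z+z^2/2}|\le e^{C\Phi(|z|)}$. The function $t\mapsto\Phi(e^t)$ is increasing and convex. By Weyl's inequality \cite[Chapter 1]{Sim05}, the sum of $\Phi$ over the moduli of the eigenvalues of a matrix is therefore at most the sum over its singular values $s_i$. Moreover $s_{2i-1}(S+T)\le s_i(S)+s_i(T)$ and $\Phi(s+s')\le C\Phi(s)+C\Phi(s')$. Hence, for all matrices $S$ and $T$,
\begin{equation}\label{det3}
|{\det}_3(1+S+T)|\le\exp\big(C\|S\|_3^3+C\|T\|_2^2\big).
\end{equation}

Let $\mathcal A$ be the set of $\xi\in\mathcal M$ with $\|A(\xi)\|_3^3\le4\,\E_*\|A\|_3^3$. It is closed and has probability at least $\frac12$. Write $\xi\in\mathcal M$ as $\xi_0+h$, with $\xi_0\in\mathcal A$ and $|h|=\operatorname{dist}(\xi,\mathcal A)$. Then $|h'|\le2\kF^{3/4}$. Apply \eqref{det3} with $S=A(\xi_0)+A(h')$ and $T=A(h'')$. By Lemma \ref{schatten},
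\[
\log|{\det}_3(1+A(\xi))|\le C_\varepsilon\kF^\varepsilon\big(1+\kF^{-1/4}\operatorname{dist}(\xi,\mathcal A)^2\big).
\]
For $\varepsilon<\frac14$ the coefficient of the squared distance tends to zero, and (G2) gives \eqref{large2}.
\end{proof}

\section{Expansion in Diagrams}\label{sec:diag}

\begin{lem}[Expansion of the Partition Function]\label{taylor}
Fix $n\ge1$. If $\ell$ is large enough, then
\[
\log\tr e^{-\beta\Hc_\tau}+\beta\hbar^{-2}\sum_{j=1}^nE_N^{(j)}\prec\hbar^n .
\]
Moreover $E_N^{(j)}\prec\hbar^{j+1}$ for $2\le j\le n$.
\end{lem}

\begin{proof}
\textbf{Small fields.} Let $\mathcal G=\mathcal M\cap\{\|A\|_4\le\frac12,\ |\tr A^3|\le1\}$. By \eqref{moments} and (G1), the probability of $\mathcal G^c$ is at most $\exp(-\kF^{1/4})$. By Lemma \ref{lindhard}, $|E_N^{(1)}|\le C\hbar$, so $Z_1\ge e^{-C\beta\kF}$. Lemmas \ref{field} and \ref{large} and the Cauchy--Schwarz inequality now give
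\begin{equation}\label{small}
\tr e^{-\beta\Hc_\tau}=Z_1\Big(\E_*\big[{\det}_3(1+A)1_{\mathcal G}\big]+\Oc(\hbar^\infty)\Big).
\end{equation}
On $\mathcal G$ we have ${\det}_3(1+A)=e^{\theta(1)}$, where
\[
\theta(s)=\sum_{m\ge3}s^{m-2}\,\frac{(-1)^{m+1}}m\tr A^m .
\]
For $0\le s\le1$ and $r\ge2$, on $\mathcal G$,
\[
|\theta(s)|\le C,\qquad|\theta'(s)|\le|\tr A^3|+C\|A\|_4^4,\qquad|\theta^{(r)}(s)|\le C_r\|A\|_{r+2}^{r+2}.
\]
By \eqref{moments} and H\"older's inequality, the $r$--th derivative of $e^{\theta(s)}$ is $\prec\hbar^{r/2}$ in $L^1(\mathcal G)$. We apply Taylor's formula at $s=0$, with remainder of order $2n$. The Taylor coefficients are polynomials in $\xi$, so removing $1_{\mathcal G}$ from their expectations costs $\Oc(\hbar^\infty)$.

Let $b_r$ be the coefficient of $s^r$ in the formal power series $\log\E_*e^{\theta(s)}$. Then $b_r\prec\hbar^{r/2}$. For odd $r$ we have $b_r=0$, by the symmetry $\xi\mapsto-\xi$. Taking the logarithm in \eqref{small}, we obtain
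\begin{equation}\label{cumulants}
\log\tr e^{-\beta\Hc_\tau}-\log Z_1-\sum_{j=2}^nb_{2j-2}\prec\hbar^n .
\end{equation}

\paragraph{Evaluation of the coefficients.} By Wick's theorem, $b_{2j-2}$ is the sum over the diagrams of order $j$, with weights $1/r!$, evaluated in discrete periodic time. The lines of the loops carry $G_p^\beta$ with $p\in\sh$, and the pairs carry \eqref{cov}. The signs agree with our definition because $\sum_im_i$ is even. We compare with the continuous values in three steps. All errors below are multiplied by at most $\kF^C$, which accounts for the momentum sums and for powers of $\beta$.

First, split each pair into its instantaneous part and $w_k^\tau$, and carry out the time sums fixed by the instantaneous parts. Lattice points at which two of the remaining times coincide contribute $\Oc(\tau\kF^C)$. Elsewhere we replace $w_k^\tau$ by $w_k$, with an error of the same size.

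Second, all remaining factors are bounded by $\kF^Ce^{-c|t|}$, where $|t|$ is the periodic distance of the two times (see Lemma \ref{lindhard} for $w_k$). Let $\mathfrak l$ be the number of lines. Configurations with a line longer than $\beta/(4\mathfrak l)$ contribute $\Oc(\hbar^\infty)$. Translation invariance lets us set one time to zero and extract a factor $\beta$. As the diagram is connected, the other configurations lift uniquely to the real line. There $G_p^\beta$ can be replaced by its term with $r=0$, at a cost $\Oc(\hbar^\infty)$. The resulting integrand is bounded by $\kF^C$, and is Lipschitz with constant $\kF^C$ on each region of fixed time ordering. So the Riemann sum differs from the integral by $\Oc(\tau\kF^C)$. The restriction on the lengths of the lines can then be removed again.

Third, a loop has at least three vertices, and an instantaneous line identifies only two times. Outside a null set, the times on a loop are therefore not all equal. The product of its propagators then vanishes unless the loop visits both $\BF$ and its complement. Hence only momenta at bounded distance from the Fermi surface contribute. For these the restriction to $\sh$ is void and $e_p'=e_p$.

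The same observations show that the integrals defining $E_N^{(j)}$ converge absolutely. We conclude that
\[
b_{2j-2}=-\beta\hbar^{-2}E_N^{(j)}+\Oc(\tau\kF^C).
\]
Choose $\ell$ so large that all errors $\tau\kF^C$ are at most $\hbar^n$. Both claims follow from \eqref{tilt}, \eqref{cumulants} and $b_{2j-2}\prec\hbar^{j-1}$.
\end{proof}

\section{Proof of the Main Result}

\begin{proof}[Proof of Theorems \ref{main} and \ref{range}]
Assume \eqref{L} and let $\mathcal E=\hbar^{-2}\sum_{j\le n}E_N^{(j)}$. Let $\mu_0\le\mu_1\le\dots$ be the eigenvalues of $\Hc_\tau$ on $\mathcal F_\sh$, and put $z_i=e^{-\beta_0(\mu_i-\mathcal E)}$. Lemma \ref{taylor}, used at $\beta_0$ and at $2\beta_0$, gives
\[
\sum_iz_i-1\prec\hbar^n,\qquad\sum_iz_i^2-1\prec\hbar^n .
\]
Since $\sum z_i^2\le z_0\sum z_i$, it follows that $z_0-1\prec\hbar^n$ and $\sum_{i\ge1}z_i\prec\hbar^n$. Thus
\[
\mu_0-\mathcal E\prec\hbar^n,\qquad\mu_1-\mu_0\ge c/\log\kF .
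\]

The estimates of Sections \ref{sec:shell}--\ref{sec:diag} depend on $V$ only through $\Sc$, an upper bound on $|\hat V|$, and a lower bound on the left side of \eqref{L}. They therefore hold uniformly for $sV$ with $0\le s\le1$. Along this path the lowest eigenvalue of $\Hc_\tau$ stays simple. Its particle number is then constant, and equals $N$ as it does for $s=0$. Since $\|\Hc_\tau-\Hc_\sh\|\le\hbar^n$, we obtain
\begin{equation}\label{Es}
E_\sh-\mathcal E\prec\hbar^n .
\end{equation}
Also, $E_\sh$ is a simple eigenvalue of $\Hc_\sh$, with a gap of at least $c/\log\kF$. With Lemma \ref{shell}(i) and $\widetilde E_N=E_N^{\rm pw}+\hbar^2E_\sh$, this proves Theorem \ref{range}(i).

Now let $V$ be stable. By Lemma \ref{shell}(ii), $E\le E_\sh\le E+\Oc(\hbar^\infty)$. So \eqref{Es} gives \eqref{expansion}. If the ground state space of $H_N$ had dimension at least two, the same lemma and the min--max principle would give two eigenvalues of $\Hc_\sh$ below $E_\sh+\Oc(\hbar^\infty)$. This contradicts the gap.

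The bounds on $E_N^{(j)}$ are contained in Lemmas \ref{taylor} and \ref{lindhard}. The identity $E_N^{\rm HF}=E_N^{\rm pw}$ and Theorem \ref{range}(ii) are proved in Appendix \ref{app:HF}.
\end{proof}

\appendix

\section{Thomas--Fermi and Hartree--Fock Theory}\label{app:HF}

\begin{lem}[Coercivity]\label{TF}
If $V$ is stable, there is $\delta>0$ such that, for all $\varrho$,
\[
\mathcal T(\varrho)+\mathcal V(\varrho)\ge\delta\Big(\mathcal T(\varrho)+\sum_{k\in\Sc}|\hat\varrho(k)|^2\Big).
\]
\end{lem}

\begin{proof}
We have $\mathcal T=\langle t(\varrho)\rangle$ with $t(\varrho)=\frac35\kappa^2(\varrho^{5/3}-1-\frac53(\varrho-1))\ge c(1-\varrho)_+^2$. Hence
\begin{equation}\label{CK}
|\hat\varrho(k)|\le2\langle(1-\varrho)_+\rangle\le C\,\mathcal T^{1/2}\qquad(k\ne0).
\end{equation}
So it suffices to prove $\mathcal T+\mathcal V\ge\delta\mathcal T$.

If this fails, there are $\varrho_m$ with $\mathcal V(\varrho_m)<-(1-\frac1m)\mathcal T(\varrho_m)$. The functional $\mathcal V$ is bounded and weakly continuous, so the sequence is bounded in $L^{5/3}$ and every weak limit point has $\mathcal T+\mathcal V\le0$. By stability the limit is $1$. Thus $\mathcal V(\varrho_m)\to0$ and $0<\mathcal T(\varrho_m)\to0$.

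Fix a small $\eta>0$. Where $|\varrho-1|\le\eta$, we have $t(\varrho)\ge\frac13\kappa^2(1-C\eta)(\varrho-1)^2$. Elsewhere $t(\varrho)\ge c_\eta|\varrho-1|$, so this region contributes only $\Oc(\mathcal T)$ to each Fourier coefficient. Using Parseval's identity for the first region,
\[
\sum_{k\in\Sc}|\hat\varrho_m(k)|^2\le\big(3\kappa^{-2}+C\eta+o(1)\big)\mathcal T(\varrho_m).
\]
Since $\frac32\kappa^{-2}=2\pi\kappa$, this contradicts \eqref{L} when $\eta$ is small.
\end{proof}

\paragraph{The threshold.} Let $s_*$ be the supremum of all $s$ with $\mathcal T+s\mathcal V\ge0$. It is positive by \eqref{CK}. For $s<s_*$ we have $\mathcal T+s\mathcal V\ge\delta\mathcal T$ with some $\delta>0$. So $\varrho\equiv1$ is the only minimizer, and testing with $\varrho=1+\eta\cos(k\cdot x)$ gives \eqref{L} for $sV$. For $s>s_*$ the constant density is not a minimizer.

\paragraph{The Hartree--Fock minimizer.} For $\hat V\ge0$ the identity $E_N^{\rm HF}=E_N^{\rm pw}$ is proved in \cite[Appendix A]{BNPSS21}, following \cite{GHL19}. Let $V$ be stable and let $\gamma=P+Q$ be a projection of rank $N$. With $U_k=e^{ik\cdot x}$, the expectation of $\Hc$ in the corresponding Slater determinant is
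\[
K(\gamma)+\frac\hbar2\sum_{k\in\Sc}\hat V(k)\Big(|\tr U_k\gamma|^2-\tr\big(U_kPU_k^*+U_k^*PU_k\big)Q-\tr U_kQU_k^*Q\Big).
\]
The last two traces are together bounded by $3\sum_pq_p\le6K(\gamma)$. By Lemma \ref{onebody} the whole expression is at least $(c-C\hbar)K(\gamma)\ge0$. Hence $E_N^{\rm HF}=E_N^{\rm pw}$.

\paragraph{Proof of Theorem \ref{range}(ii).} Choose $\varrho$ with $\mathcal T(\varrho)+\mathcal V(\varrho)<0$. By density in $L^{5/3}$, we may take it constant on the cubes of a grid. Distribute the $N$ particles among the cubes in proportion to $\varrho$, and fill the lowest Dirichlet eigenfunctions in each cube. The exchange energy of this Slater determinant is $\Oc(1)$, because $V$ is bounded. By Weyl's law its energy is $E_N^{\rm pw}+N(\mathcal T(\varrho)+\mathcal V(\varrho))+o(N)$, which proves the inequality.

For an example, let $\hat V(k)=-v$ for $0<|k|\le R$ and $\hat V(k)=0$ otherwise, where $0<v<(2\pi\kappa)^{-1}$. Then \eqref{L} holds. Let $\varrho$ be the normalized indicator function of the ball of radius $1/R$. Then $|\hat\varrho(k)|\ge\cos1$ on $\Sc$, so $\mathcal T(\varrho)+\mathcal V(\varrho)\le CR^2-cvR^3$. This is negative for large $R$. \qed

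\section{Lattice Point Estimates}

\begin{lem}[Points on Circles]\label{circle}
Fix $k\in\Z^3\setminus\{0\}$. For all $m\ge0$ and $m'\in\Z$, the number of $p\in\Z^3$ with $|p|^2=m$ and $p\cdot k=m'$ is at most $C_\varepsilon(1+m)^\varepsilon$.
\end{lem}

\begin{proof}
The vector $|k|^2p-m'k$ lies in the planar lattice $k^\perp\cap\Z^3$, and its squared length is a fixed integer $r\le|k|^4m$. By the classical divisor bound, a positive definite integral binary quadratic form represents $r$ in at most $C_\varepsilon(1+r)^\varepsilon$ ways.
\end{proof}

\begin{lem}[Lindhard Function]\label{lindhard}
Fix $k\ne0$ and let $u=|\nu|/(2\kF|k|)$. Then
\begin{equation}\label{lind}
\Pi_k(\nu)=2\pi\kF\big(1-u\arctan u^{-1}\big)+\Oc\Big(\frac{\kF^{2/3}\log\kF}{1+u^2}\Big).
\end{equation}
Under \eqref{L} we have $E_N^{(1)}=E_N^{\rm RPA}+\Oc(\hbar^{4/3}\log\kF)$. Moreover, in a strip $|\Im\nu|\le c$ the function $x_k$ is analytic, with $\Re(1+x_k)\ge c$ and $|x_k|\le\kF^C/(1+|\nu|^2)$. Finally, $w_k$ is Lipschitz and $|w_k(t)|+|w_k'(t)|\le\kF^Ce^{-c|t|}$.
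\end{lem}

\begin{proof}
Let $g$ be the greatest common divisor of the components of $k$. For $m\in g\Z$, the integer points of the plane $p\cdot k=m$ form a translate of a fixed lattice of covolume $|k|/g$. On this plane $\lambda_{k,p}$ has the constant value $\lambda=2m-|k|^2$.

If $\lambda\ge1$ and $m\le\kF|k|$, the plane meets $L_k$ in an annulus of area $\pi\lambda$. By van der Corput's estimate, a disc of radius $r\le C\kF$ contains area divided by covolume lattice points, up to $\Oc(\kF^{2/3})$, uniformly in its center \cite{Hux96}. So the annulus contains $\pi g\lambda/|k|+\Oc(\kF^{2/3})$ points. Only boundedly many further planes meet $L_k$. Each contains $\Oc(\kF)$ of its points, with $\lambda$ of order $\kF$.

The values of $\lambda$ have spacing $2g$. Comparing the sum over $\lambda$ with an integral gives
\[
\Pi_k(\nu)=\frac\pi{|k|}\int_0^{2\kF|k|}\frac{\lambda^2\,\di\lambda}{\lambda^2+\nu^2}+\Oc\Big(\frac{\kF^{2/3}\log\kF}{1+u^2}\Big),
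\]
which is \eqref{lind}. In particular \eqref{L} implies $1+x_k\ge c$ on the real axis. Inserting \eqref{lind} in $E_N^{(1)}$ and using $\int_0^\infty(1-u\arctan u^{-1})\di u=\pi/4$, we obtain $E_N^{\rm RPA}$ with the stated error.

Let $|\Im\nu|\le b$ with $b$ small. Since $\lambda\ge1$, we have $|\nu^2-(\Re\nu)^2|\le2b(\lambda^2+(\Re\nu)^2)$. Hence $|\Pi_k(\nu)-\Pi_k(\Re\nu)|\le Cb\,\Pi_k(\Re\nu)$, which gives the bounds in the strip. Finally,
\[
w_k(t)=-\hbar^2\hat V(k)^2\sum_{p\in L_k}e^{-\lambda_{k,p}|t|}+\hbar\hat V(k)\int\frac{\di\nu}{2\pi}\,e^{i\nu t}\frac{x_k(\nu)^2}{1+x_k(\nu)} .
\]
Shifting the contour to $\Im\nu=\pm b$ proves the decay of $w_k$ and of $w_k'$.
\end{proof}

\end{document}
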